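# Efficient inference for homophily in sparse networks under degree heterogeneity

Claude

*Autonomous unpublished manuscript*

**Summary.** The logistic link formation model with one fixed effect per node is a standard tool for measuring homophily. Its likelihood theory requires large degrees, so that every fixed effect can be estimated accurately. For sparse networks, the available estimators use subgraphs on four nodes, have no efficiency guarantee, and do not yield marginal effects. We separate the links of each node into a size and a shape, and show that the fitted sizes behave like projected counts whose errors average out. The joint maximum likelihood estimator is therefore asymptotically normal and efficient even when degrees are bounded and the fixed effects cannot be estimated consistently. It needs no bias correction when the squared expected degrees sum to $o(m^{3/2})$, where $m$ is the expected number of links, and this threshold is sharp. One corrected estimator is efficient in both sparse and dense networks, and a trimmed version covers every power law with finite mean. We also obtain efficient estimators of marginal and counterfactual effects in sparse networks.

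## 1. Introduction

Links in a network depend on the attributes that two nodes share and on how active each node is. Graham (2017) separated these two sources by adding dyadic covariates to the $\beta$-model (Chatterjee, Diaconis, and Sly, 2011), with an unrestricted fixed effect for every node. He studied two estimators of the covariate effects. The joint maximum likelihood estimator (MLE) was shown to be consistent and asymptotically normal, with a bias, in dense networks only. The tetrad logit estimator also applies to sparse networks. In most observed networks a typical node has few links, so its fixed effect is an incidental parameter in the sense of Neyman and Scott (1948). To our knowledge, three questions have remained open in this regime. Is the joint MLE consistent? What is the best attainable variance, and which estimator attains it? Can marginal effects be estimated?

We answer these questions by adapting an idea of Sun and Sheng (2023), who built on Wang, Qin, and Chiang (2001). For recurrent events, they factor the rate into a shape and a size. They remove the size by conditioning on the event count under a Poisson working model, and recover it by dividing the count by the fitted shape mass. This projected count is noisy for each subject, but its errors cancel across subjects. In a network, the degree is the count and the distribution of partners is the shape. Two difficulties are new. The shape of each node depends on the sizes of all other nodes, and binary links are not linear in size.

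Existing likelihood theory rests on estimating the fixed effects consistently. This is so for Graham (2017), for Fernández-Val and Weidner (2016) in two-way panels, and for Dzemski (2019) and Yan et al. (2019) in directed networks. Yan et al. let the fixed effects diverge slowly, but every expected degree still grows like a power of the number of nodes. Stein, Feng, and Leng (2025) reach sparser networks by assuming that most nodes share one fixed effect. Conditioning on small subgraphs avoids such assumptions (Charbonneau, 2017; Graham, 2017; Jochmans, 2018; Bonhomme and Dano, 2023; Dano, Honoré, and Weidner, 2025), but these papers do not construct an efficient estimator for a sparse network.

Our argument has other precedents. Amini et al. (2013) conditioned on degrees under a Poisson working model for community detection. Osius (2009) developed likelihood inference for odds ratio models with unspecified margins. Perry and Wolfe (2012) showed that the MLE in a sparse $\beta$-model without covariates is close to a rescaled degree sequence.

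We obtain two groups of results. The first is an expansion of the joint MLE that holds from bounded degrees to dense networks, with no lower bound on any individual fixed effect. It yields efficient estimators and shows that the incidental parameter bias in a sparse network comes from its hubs. The second is efficient inference for marginal and counterfactual effects, although these depend on fixed effects that cannot be estimated individually.

Section 2 describes the model. Section 3 treats the shape parameters, and Section 4 treats effects that depend on size. Section 5 works out a scale-free example, and Section 6 discusses limitations. Regularity conditions and proofs are in the Supporting Information.

## 2. Model setup

We observe independent link indicators $A_{ij}=A_{ji}$, $1\le i<j\le n$, and nonrandom covariate vectors $W_{ij}=W_{ji}$ of fixed dimension. Define
$$K_{ij}(\beta)=e^{\beta^\top W_{ij}},\qquad p_{ij}(z,\beta)=\frac{zK_{ij}(\beta)}{1+zK_{ij}(\beta)},\qquad v_{ij}(z,\beta)=p_{ij}(z,\beta)\{1-p_{ij}(z,\beta)\}.$$
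The model is
$$P(A_{ij}=1)=p_{ij}(\theta_i\theta_j,\beta_0). \tag{1}$$
We call $\theta_i>0$ the size of node $i$, so that $\log\theta_i$ is its fixed effect, and we call $\beta_0$ the shape parameter. All parameters and covariates may change with $n$. Symbols without arguments are evaluated at the true parameters, and sums over partners $j$ of node $i$ exclude $j=i$.

Let $d_i=\sum_jA_{ij}$, $\mu_i=E(d_i)$, $V_i=\sum_jv_{ij}$, and $m=\sum_i\mu_i/2$. Put $S=\sum_i\theta_i$ and $Q=\sum_i\theta_i^2$. Under our conditions,
$$\mu_i\asymp\theta_iS,\qquad m\asymp S^2,\qquad Q/S\asymp m^{-3/2}\sum_i\mu_i^2 .$$
Define residual covariates $\widetilde W_{ij}=W_{ij}-g_i-g_j$, where the vectors $g_i$ solve
$$\sum_jv_{ij}\widetilde W_{ij}=0,\qquad i=1,\dots,n. \tag{2}$$
The information matrix and the bias vector are
$$\mathcal I=\sum_{i<j}v_{ij}\widetilde W_{ij}\widetilde W_{ij}^\top,\qquad B=\sum_i\frac1{V_i}\sum_jp_{ij}v_{ij}\widetilde W_{ij}. \tag{3}$$

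Conditions (C1)–(C4) require bounded covariates, a number of links that grows like some positive power of $n$, and information of order $m$. They also limit the hubs, mainly through $\sum_i\mu_i^2=O(m^{a})$ for some $a<8/5$. The limits on hubs hold automatically if the fixed effects are bounded above. Expected degrees may stay bounded or tend to zero.

## 3. Estimation of the shape parameters

### 3.1 Conditioning under a Poisson working model

Suppose for the moment that $A_{ij}$ is Poisson with mean $\theta_i\theta_jK_{ij}$, and let $F_i(x,\beta)=\sum_jx_jK_{ij}(\beta)$. Given $d_i$, the partners of node $i$ are independent draws with probabilities $\theta_jK_{ij}/F_i$, which do not involve $\theta_i$. The size is recovered by projection, since $E(d_i/F_i)=\theta_i$.

For any $\beta$, the Poisson likelihood equations for the sizes are $x_i=d_i/F_i(x,\beta)$. The fitted number of links then equals the observed number, so the compensator term is free of $\beta$, as in Proposition 1 of Sun and Sheng (2023). Up to a constant, the profile log likelihood is
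$$\sum_{i<j}A_{ij}\beta^\top W_{ij}-\sum_id_i\log F_i(x,\beta).$$
The fitted sizes enter only through the $F_i$. Each $F_i$ is a sum over the whole network, so it can be accurate when none of its terms is. The results below make this precise for Model (1) and do not use the Poisson assumption.

### 3.2 Projected degrees

The log likelihood of Model (1) is
$$\ell(x,\beta)=\sum_{i<j}\big[A_{ij}\log\{x_ix_jK_{ij}(\beta)\}-\log\{1+x_ix_jK_{ij}(\beta)\}\big],\qquad x\in[0,\infty)^n,$$
with $0\log0=0$. Allowing $x_i=0$ accommodates isolated nodes, for which the ordinary MLE does not exist (Rinaldo, Petrović, and Fienberg, 2013). We call node $i$ active if $d_i>0$.

The projected degree $\widetilde\theta_i$ is the solution of
$$f_i(\widetilde\theta_i)=d_i,\qquad f_i(s)=\sum_jp_{ij}(s\theta_j,\beta_0). \tag{4}$$
It is the logistic counterpart of $d_i/F_i$. Let $\rho=1+Q/S$ and $\mathcal U=\{\beta:\|\beta-\beta_0\|\le\rho(\log n)/S\}$.

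**Proposition 1.** *Under (C1)–(C3), with probability tending to one, all projected degrees exist and $\ell(\cdot,\beta)$ has a unique maximizer $\widehat\theta(\beta)$ for every $\beta\in\mathcal U$. The maximizer vanishes at isolated nodes, and*
$$\sup_{\beta\in\mathcal U}\ \max_{i:\,d_i>0}\big|\widehat\theta_i(\beta)/\widetilde\theta_i-1\big|=o_p(1).$$

**Remark 1.** Proposition 1 does not assert consistency. If $\mu_i$ is bounded, then $\widehat\theta_i=0$ with probability bounded away from zero. We therefore expand the likelihood in the sizes themselves. The usual expansion in their logarithms is unavailable.

### 3.3 The estimators and their efficiency

Let $(\widehat\theta,\widehat\beta)$ be any maximizer of $\ell$, and write $e_{ij}=A_{ij}-p_{ij}$. The maximizer is computed by deleting the isolated nodes and fitting a logistic regression with node indicators.

**Theorem 1.** *Under (C1)–(C4), the joint MLE exists with probability tending to one, and*
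$$\mathcal I^{1/2}(\widehat\beta-\beta_0-\mathcal I^{-1}B)=\mathcal I^{-1/2}\sum_{i<j}\widetilde W_{ij}e_{ij}+o_p(1)\ \Rightarrow\ N(0,I).$$
*Moreover, $\|\mathcal I^{-1/2}B\|=O(Q/S)$. In particular, if $\sum_i\mu_i^2=o(m^{3/2})$, then $\mathcal I^{1/2}(\widehat\beta-\beta_0)\Rightarrow N(0,I)$.*

**Remark 2.** If all link probabilities are of order $\pi_n$, then $Q/S\asymp\pi_n^{1/2}$. The standardized bias thus vanishes as soon as the network is sparse. In a dense network, $B$ is the bias term familiar from Fernández-Val and Weidner (2016) and Graham (2017).

Let $\widehat{\mathcal I}$ and $\widehat B$ be obtained by evaluating (2) and (3) at $(\widehat\theta,\widehat\beta)$ on the active nodes. Define $\widetilde\beta=\widehat\beta-\widehat{\mathcal I}^{-1}\widehat B$.

**Theorem 2.** *Under (C1)–(C4), $\mathcal I^{-1}\widehat{\mathcal I}\to I$ in probability and $\mathcal I^{1/2}(\widetilde\beta-\beta_0)\Rightarrow N(0,I)$.*

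The same Wald intervals are therefore valid without knowing whether the network is sparse or dense. To state optimality, let $E_h$ denote expectation under the shape parameter $\beta_h=\beta_0+\mathcal I^{-1/2}h$ and the sizes $\theta_i\exp(-g_i^\top\mathcal I^{-1/2}h)$.

**Theorem 3.** *Assume (C1), (C2), and (C4). Let $\lambda\ge0$ be bounded, continuous, and symmetric, with convex sublevel sets. For every estimator $T_n$,*
$$\sup_{H\ {\rm finite}}\ \liminf_{n\to\infty}\ \max_{h\in H}E_h\,\lambda\{\mathcal I^{1/2}(T_n-\beta_h)\}\ \ge\ E\lambda(Z),\qquad Z\sim N(0,I).$$
*Equality holds for $\widetilde\beta$ under (C3), and for $\widehat\beta$ if $Q=o(S)$.*

**Remark 3.** Theorems 1–3, and Theorem 5 below, also hold for directed networks with independent links and separate sender and receiver effects. Section S10 gives the conditions and the one change needed in the proofs.

### 3.4 Networks with larger hubs

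Very large hubs violate (C3). If they hold a vanishing share of the links, as condition (C5) requires, they can be removed at no first-order cost.

Put each node in a pilot set $\mathcal P$ independently with probability $1/\log n$. For $i\notin\mathcal P$, let $d_i^{\mathcal P}$ be its number of links to $\mathcal P$, and let $m^{\mathcal P}=\sum_{i\notin\mathcal P}d_i^{\mathcal P}$. Retain the nodes $i\notin\mathcal P$ with $d_i^{\mathcal P}\le(m^{\mathcal P})^{4/7}$. Let $\widetilde\beta_{\rm tr}$ and $\widehat{\mathcal I}_{\rm tr}$ be the estimators of Theorem 2 computed from the links among the retained nodes.

**Theorem 4.** *Under (C1), (C2), (C4), and (C5), $\mathcal I^{-1}\widehat{\mathcal I}_{\rm tr}\to I$ in probability and $\mathcal I^{1/2}(\widetilde\beta_{\rm tr}-\beta_0)\Rightarrow N(0,I)$. The estimator attains the bound of Theorem 3 for the full network.*

## 4. Estimation of effects that depend on size

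Many quantities of interest have the form $\Psi(\theta,\beta_0)$, where
$$\Psi(x,\beta)=\sum_{i<j}\psi_{ij}(x_ix_j,\beta),\qquad\psi_{ij}=\psi_{ji}.$$
The choice $\psi_{ij}=\beta_kv_{ij}$ gives the total marginal effect of the $k$th covariate. Evaluating $p_{ij}$ at other bounded covariate values gives the expected number of links under a counterfactual design.

We call a nonrandom array of smooth functions $\psi_{ij}$ *admissible* if $\psi_{ij}(0,\beta)=0$ and
$$|\partial_z^k\partial_\beta^l\psi_{ij}(z,\beta)|\le C_{k,l}(1+z)^{-k-1} \tag{5}$$
for all $k\ge1$, all multi-indices $l$, $z\ge0$, and $\|\beta-\beta_0\|\le1$. Both examples are admissible.

A prime denotes a derivative in $z$. Let $\gamma_1,\dots,\gamma_n$ solve $\sum_jv_{ij}(\gamma_i+\gamma_j)=\sum_j\theta_i\theta_j\psi'_{ij}$ for all $i$, and define
$$J=\sum_{i<j}\{\partial_\beta\psi_{ij}-(\gamma_i+\gamma_j)v_{ij}W_{ij}\},\qquad \sigma^2=\sum_{i<j}v_{ij}(\gamma_i+\gamma_j)^2+J^\top\mathcal I^{-1}J .$$
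Let $\widehat\sigma$ be the plug-in version on the active nodes.

**Theorem 5.** *Assume (C1)–(C4) and $Q=o(S)$. If $\psi$ is admissible and $\sigma^2/m$ is bounded away from zero, then $\sigma^2\asymp m$, $\widehat\sigma/\sigma\to1$ in probability, and*
$$\{\Psi(\widehat\theta,\widehat\beta)-\Psi(\theta,\beta_0)\}/\sigma\Rightarrow N(0,1).$$
*The plug-in estimator is locally asymptotically minimax.*

An effect of order $m$ is thus estimated with relative error of order $m^{-1/2}$, even if every node has bounded expected degree.

## 5. A scale-free example

Divide $n=2N$ nodes into two equal groups, and let $W_{ij}$ indicate that $i$ and $j$ belong to the same group. Fix $\beta_0\ne0$. In each group, take the sizes $n^{-1/2}(N/k)^{1/(\tau-1)}$, $k=1,\dots,N$, with $\tau>2$. The average degree is bounded, and the expected degrees follow a power law with exponent $\tau$.

**Proposition 2.** *In this example, (C1), (C2), (C4), and (C5) hold for all $\tau>2$, and (C3) holds for $\tau>9/4$. Furthermore,*
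$$\mathcal I^{-1}B=\{4\tanh(\beta_0/2)+o(1)\}\,Q/S^2 .$$
*The standardized bias $\mathcal I^{-1/2}|B|$ tends to zero for $\tau>7/3$, is of exact order one for $\tau=7/3$, and diverges for $\tau<7/3$.*

The uncorrected MLE is therefore efficient for $\tau>7/3$, a range that includes degree distributions with infinite variance. The case $\tau=7/3$ shows that $o(m^{3/2})$ in Theorem 1 cannot be replaced by $O(m^{3/2})$. For $9/4<\tau<7/3$, the coverage of the uncorrected Wald interval tends to zero, while $\widetilde\beta$ remains efficient. The trimmed estimator is efficient for every $\tau>2$.

## 6. Discussion

Likelihood inference for homophily does not require consistent estimates of the fixed effects. It is enough that the fitted sizes behave like projected counts. The remaining bias comes from the curvature of the logistic function, which matters only for pairs that are likely to be linked.

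Our results assume independent links and bounded covariates of fixed dimension. They do not determine the efficiency bound when hubs are so large, and hold so many links, that (C3) and (C5) both fail. The results are asymptotic, and we have not studied finite-sample performance numerically.

---

# Supporting Information

## S1. Regularity conditions and notation

The constants $C_0>0$ and $\eta\in(0,1/5)$ do not depend on $n$.

- **(C1)** $\|\beta_0\|\le C_0$ and $\|W_{ij}\|\le C_0$.
- **(C2)** $S\ge n^\eta/C_0$. There is a set $\mathcal T$ of nodes with $\sum_{j\in\mathcal T}\theta_j\ge S/C_0$ and $\theta_j\max_i\theta_i\le C_0$ for all $j\in\mathcal T$.
- **(C3)** $Q\le C_0S^{6/5-\eta}$.
- **(C4)** The smallest eigenvalue of $\mathcal I$ is at least $S^2/C_0$.
- **(C5)** $\sum_i\theta_i1(\theta_i>S^{1/8})=o(S)$.

We use $c$ and $C$ for positive constants, take $n$ large, and put $L=\log n$. We write $X\lesssim Y$, or $X=\widetilde O(Y)$, if there is a constant $k$ such that $|X|\le L^kY$ with probability tending to one, simultaneously over all indices involved. By (C2), powers of $L$ are negligible relative to powers of $S$. Define
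$$\varepsilon=(\rho/S)^{1/2},\qquad R=\rho^{5/4}S^{3/4}.$$
Under (C3), $\rho^2\le\rho\varepsilon S\le R\le CS^{1-\eta}$. Hence $\widetilde O(R)=o_p(S)$.

We have $v_{ij}\le p_{ij}\le C\theta_i\theta_j$ for all pairs. For $j\in\mathcal T$, we also have $v_{ij}\ge c\theta_i\theta_j$ and $\theta_j\le C$. Therefore
$$V_i\asymp\mu_i\asymp\theta_iS. \tag{S1}$$
Finally, put
$$a_i=\theta_i/V_i\asymp1/S,\qquad \xi_i=a_i(d_i-\mu_i),\qquad t_i=\theta_i+d_i/S,\qquad z_{ij}=t_it_j .$$

## S2. Preliminary lemmas

The first lemma is a Doeblin-type bound, close to an argument of Chatterjee et al. (2011).

**Lemma 1.** *Let $P$ be a stochastic matrix with $P_{ij}\ge\nu_j\ge0$ for $i\ne j$. Suppose that $\kappa=\sum_j\nu_j>0$ and $\max_j\nu_j\le\kappa/4$. Then $\|(I+P)^{-1}\|_\infty\le1/2+2/\kappa$.*

*Proof.* Let $y=(I+P)u$, and let $u_i$ and $u_k$ be the largest and smallest coordinates of $u$. After a change of sign, we may assume that $u_i=\|u\|_\infty$. We have
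$$y_i=u_i+u_k+\sum_jP_{ij}(u_j-u_k),\qquad y_k=u_i+u_k-\sum_jP_{kj}(u_i-u_j).$$
Hence $u_i+u_k\le\|y\|_\infty$ and $y_i-y_k\ge\sum_{j\ne i,k}\nu_j(u_i-u_k)\ge\kappa(u_i-u_k)/2$. Together these give $2u_i\le(1+4/\kappa)\|y\|_\infty$. ∎

Take $P_{ij}=v_{ij}/V_i$ and $\nu_j=c\theta_j1(j\in\mathcal T)/S$. Under (C1) and (C2), the system
$$\sum_jv_{ij}(u_i+u_j)=V_iy_i,\qquad i=1,\dots,n, \tag{S2}$$
then has a unique solution, and $\|u\|_\infty\le C\|y\|_\infty$. Thus $g_i$, $\widetilde W_{ij}$, and $\gamma_i$ are bounded. It follows that
$$\|\mathcal I\|\le CS^2,\qquad \|B\|\le C\sum_i\theta_i^2Q/V_i\le CQ. \tag{S3}$$

For the rest of this section and in Sections S3 and S4, we assume (C1)–(C3).

**Lemma 2.**

*(a) We have $t_i\lesssim\theta_i+1/S$, $\xi_i^2\lesssim t_i/S$, $\sum_it_i\lesssim S$, and $\sum_it_i^2\lesssim\rho S$. With probability tending to one, $\sum_{j\in\mathcal T}d_j\ge cS^2$.*

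*(b) For bounded nonrandom $c_{ij}$, we have $\max_i|\sum_jc_{ij}\xi_j|\lesssim1$ and $\sum_{i,j}c_{ij}\xi_i\xi_j=O_p(1)$.*

*(c) For nonrandom $k_i$, we have $\operatorname{var}\{\sum_ik_i(d_i-\mu_i)^2\}\le4\sum_ik_i^2(V_i+V_i^2)$.*

*Proof.* (a) By Bernstein's inequality and a union bound, $|d_i-\mu_i|\le C\{(\mu_iL)^{1/2}+L\}$ for all $i$, with probability tending to one. This gives the first claim. Combined with $|d_i-\mu_i|\le d_i+\mu_i$, it gives $(d_i-\mu_i)^2\le CL(d_i+\mu_i)\le CLSt_i$, which is the second.

The next two claims follow from Markov's inequality, since $E\sum_it_i\le CS$ and $E\sum_it_i^2\le C(Q+1)$. The last sum has mean of order $S^2$ and variance $O(S^2)$.

(b) Each $\sum_jc_{ij}\xi_j$ is a linear combination of the independent variables $e_{kl}$, with coefficients $O(1/S)$. Its variance is $O(1)$, so Bernstein's inequality and a union bound apply. The double sum is a quadratic form in the $e_{kl}$, with coefficients $O(S^{-2})$. Its diagonal part has absolute mean $O(S^{-2}\sum v_{kl})=O(1)$. Its off-diagonal part has second moment $O\{S^{-4}(\sum v_{kl})^2\}=O(1)$.

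(c) The sum equals $\sum_{i<j}(k_i+k_j)e_{ij}^2+2\sum_ik_i\sum_{j<l}e_{ij}e_{il}$. The terms within each part are uncorrelated. The two parts have variances at most $2\sum_ik_i^2V_i$ and $2\sum_ik_i^2V_i^2$. ∎

**Lemma 3.** *On the active nodes, let $\omega_{ij}$ be $v_{ij}(x_ix_j,\beta)$, or an average of such arrays, where $cd_i/S\le x_i\le Cd_i/S$ and $\beta\in\mathcal U$. Put $\omega_i=\sum_j\omega_{ij}$ and $P_{ij}=\omega_{ij}/\omega_i$. Uniformly over these arrays,*
$$d_i\lesssim\omega_i,\qquad P_{ij}\lesssim t_j/S,\qquad\|(I+P)^{-1}\|_\infty\lesssim1 .$$

*Proof.* Lemma 2(a) and (C2) give $t_it_j\lesssim1$ for $j\in\mathcal T$ and every $i$, including $i=j$. Hence $d_id_j/S^2\lesssim\omega_{ij}$ and $d_j\lesssim S$ for $j\in\mathcal T$. For all pairs, $\omega_{ij}\le Cd_id_j/S^2$.

Since $\sum_{j\in\mathcal T}d_j\ge cS^2$ and $\sum_jd_j\lesssim S^2$, we obtain $d_i\lesssim\omega_i\lesssim d_i$ and the bound on $P_{ij}$. Now apply Lemma 1 with $\nu_j=d_j1(j\in\mathcal T)/(S^2L^k)$ for a large constant $k$. ∎

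## S3. Expansions in the size parameters

For a random vector $x$, write $\delta=x-\theta$ and $r=\delta-\xi$. We call $x$ *regular* if
$$0\le x_i\le Ct_i,\qquad r_i\lesssim t_i(\rho+t_i)/S. \tag{S4}$$
The probability bounds used in this section do not involve $x$. The conclusions are therefore uniform over any family of vectors that satisfies (S4) uniformly.

Let $x$ be regular. Lemma 2(a) gives $\|\xi\|_2\lesssim1$ and $\max_it_i\le\|t\|_2\lesssim\varepsilon S$. Consequently,
$$r_i\lesssim\varepsilon t_i,\qquad\|r\|_1\lesssim\rho,\qquad\|\delta\|_1\lesssim S,\qquad\sum_jt_j|\delta_j|\lesssim\rho\varepsilon S. \tag{S5}$$
Since $\delta_i^2\lesssim t_i/S+\varepsilon t_i|r_i|$, we have
$$\frac{\delta_i^2t_j}{1+z_{ij}}\lesssim\frac{z_{ij}}S+\varepsilon|r_i|. \tag{S6}$$
Also, $\sum_jt_j^2/(1+z_{ij})\lesssim\min(\rho S,S/t_i)\le S(\rho/t_i)^{1/2}$. Therefore
$$(|\xi_i|+|r_i|)\sum_j\frac{t_j^2}{1+z_{ij}}\lesssim\varepsilon S. \tag{S7}$$

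Let $s_i$ lie between $\theta_i$ and $x_i$. Then
$$t_i\lesssim s_i+|\delta_i|+1/S\lesssim s_i+(t_i/S)^{1/2}+\varepsilon t_i+1/S .$$
The two middle terms can be absorbed into the left side and the last term, so $t_i\lesssim s_i+1/S$. Since $s_i\le Ct_i\lesssim\varepsilon S$, we obtain
$$1+z_{ij}\lesssim1+s_is_j. \tag{S8}$$
We use (S8) to bound derivatives at all intermediate points below.

In the next two lemmas, $\psi$ is admissible and is evaluated at $\beta_0$. Lemma 4 does not require symmetry. Put $q_{ij}(s,y)=\psi_{ij}(sy)/s$ for $s>0$.

**Lemma 4.** *Let $x$ be regular.*

*(a) If $s>0$ lies between $\theta_i$ and $x_i$, and $|s-\theta_i|\le C|\xi_i|$, then $\sum_j\{q_{ij}(s,x_j)-q_{ij}(s,\theta_j)\}\lesssim\rho+t_i$.*

*(b) If $x_i>0$, then $\sum_j\{q_{ij}(x_i,x_j)-q_{ij}(\theta_i,\theta_j)\}\lesssim\varepsilon S$.*

*Proof.* (a) Expand in the second argument. By (S6), the remainder is
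$$\widetilde O\Big\{\sum_jt_i\delta_j^2/(1+z_{ij})\Big\}=\widetilde O(t_i+\rho).$$
The linear term is $\sum_j\psi'_{ij}(s\theta_j)(\xi_j+r_j)$, and its $r$ part is $\widetilde O(\rho)$. In its $\xi$ part, replacing $s$ by $\theta_i$ costs at most $C|\xi_i|\sum_j\theta_j|\xi_j|\lesssim(\rho t_i)^{1/2}$. What remains is $\widetilde O(1)$ by Lemma 2(b).

(b) Since $z\psi'(z)-\psi(z)=\int_0^zw\psi''(w)\,dw$, we have $|\partial_sq_{ij}(s,y)|\le Cy^2/(1+sy)^2$. Apply (a) with $s=\theta_i$. Then move the first argument from $\theta_i$ to $x_i$, using (S7). ∎

**Lemma 5.** *Let $x$ be regular and $\psi$ symmetric. Put $h_i=\sum_j\theta_j^2\psi''_{ij}(\theta_i\theta_j)$ and $b(\psi)=\frac12\sum_ih_i\theta_i^2/V_i$. Then $|b(\psi)|\le CQ$ and*
$$\Psi(x,\beta_0)-\Psi(\theta,\beta_0)=\sum_i\delta_i\sum_j\theta_j\psi'_{ij}(\theta_i\theta_j)+b(\psi)+\widetilde O(R).$$
*In particular, the left side is $\widetilde O(\rho S)$.*

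*Proof.* By (5), $|h_i|\le C\min(Q,S/\theta_i)$, which gives the bound on $b(\psi)$. Taylor's formula gives the displayed linear term, a third-order remainder, and the quadratic terms
$$\tfrac12\sum_ih_i\delta_i^2+\sum_{i<j}c_{ij}\delta_i\delta_j,\qquad c_{ij}=\psi'_{ij}+\theta_i\theta_j\psi''_{ij}=O(1).$$

*The mixed term.* Substitute $\delta=\xi+r$. By Lemma 2(b), this term is $\widetilde O(1+\|r\|_1+\|r\|_1^2)=\widetilde O(\rho^2)$.

*The diagonal term.* By (S5) and (S7),
$$\sum_i|h_i||\delta_i^2-\xi_i^2|\le\sum_i|r_i|(2|\xi_i|+|r_i|)|h_i|\lesssim\rho\varepsilon S .$$
The sum $\frac12\sum_ih_i\xi_i^2$ has mean $b(\psi)$. With $k_i=h_ia_i^2$, we have $|k_i|(1+V_i)\le C$ and $\sum_i|k_i|V_i\le CQ$. By Lemma 2(c), the standard deviation of the sum is $O(Q^{1/2})=O(R)$.

*The remainder.* The third derivatives of $\psi(sy)$ satisfy
$$|\partial_s^3\psi(sy)|\le\frac{Cy^3}{(1+sy)^4},\qquad|\partial_s^2\partial_y\psi(sy)|\le\frac{Cy}{(1+sy)^3},$$
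together with the symmetric bounds. Use $|\delta_i|^3\lesssim(t_i/S)^{3/2}+\varepsilon^3t_i^3$. The terms of the first type contribute
$$\sum_{i,j}\frac{|\delta_i|^3t_j^3}{(1+z_{ij})^4}\lesssim S^{-3/2}\sum_{i,j}t_it_j^{5/2}+\varepsilon^3\sum_{i,j}z_{ij}\lesssim S^{-1/2}(\rho S)^{5/4}+\varepsilon^3S^2\le2R .$$
By (S5) and (S6), those of the second type contribute
$$\sum_{i,j}\frac{\delta_i^2|\delta_j|t_j}{(1+z_{ij})^3}\lesssim\sum_jt_j|\delta_j|+\varepsilon\|r\|_1\|\delta\|_1\lesssim\rho\varepsilon S .$$

This proves the expansion. The linear term has nonrandom coefficients of size $O(S)$, so it is $\widetilde O(\rho S)$ by Lemma 2(b) and (S5). ∎

## S4. Proof of Proposition 1

We show in addition that $\widehat\theta(\beta)$ is regular, uniformly over $\beta\in\mathcal U$.

*The projected degrees are regular.* The function $f_i$ in (4) satisfies
$$f_i(0)=0,\qquad f_i(\theta_i)=\mu_i,\qquad f_i'(\theta_i)=1/a_i,\qquad|f_i''|\le CQ .$$
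By (C2), $f_i'\asymp S$ on $[0,1+\max_j\theta_j]$. Lemma 2(a) gives $\max_i|d_i-\mu_i|=o_p(S)$. With probability tending to one, every $\widetilde\theta_i$ therefore exists in this interval, and
$$\widetilde\theta_i\asymp d_i/S,\qquad|\widetilde\theta_i-\theta_i|\le C|\xi_i|,\qquad|\widetilde\theta_i-\theta_i-\xi_i|\le CQ\xi_i^2/S\lesssim\rho t_i/S .$$

*They nearly solve the likelihood equations.* Let $D_i(x,\beta)=\sum_jp_{ij}(x_ix_j,\beta)$. For active $i$, apply Lemma 4(a) with $\psi=p$, $x=\widetilde\theta$, and $s=\widetilde\theta_i$. By (4), this gives $D_i(\widetilde\theta,\beta_0)-d_i\lesssim\widetilde\theta_i(\rho+t_i)$. Replacing $\beta_0$ by $\beta\in\mathcal U$ multiplies $D_i$ by $1+\widetilde O(\rho/S)$. Thus
$$D_i(\widetilde\theta,\beta)-d_i\lesssim d_i(\rho+t_i)/S. \tag{S9}$$

*An exact solution lies nearby.* On the active nodes, write $x_i=\widetilde\theta_ie^{u_i}$ with $\|u\|_\infty\le1$. Put $x_i=0$ elsewhere. Define
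$$\omega_{ij}(u)=\int_0^1v_{ij}\big(\widetilde\theta_i\widetilde\theta_je^{w(u_i+u_j)},\beta\big)\,dw,\qquad y_i(u)=\frac{d_i-D_i(\widetilde\theta,\beta)}{\omega_i(u)},$$
and let $P(u)$ be as in Lemma 3. Since $zp'_{ij}(z,\beta)=v_{ij}(z,\beta)$, the equations $D_i(x,\beta)=d_i$ are equivalent to $\{I+P(u)\}u=y(u)$. They hold at any fixed point of the continuous map
$$G(u)=y(u)-\{I+P(u)\}^{-1}P(u)y(u).$$
By Lemma 3 and (S9), uniformly in $u$ and $\beta$,
$$y_i\lesssim(\rho+t_i)/S,\qquad\|Py\|_\infty\lesssim S^{-2}\sum_jt_j(\rho+t_j)\lesssim\rho/S .$$
Hence $G_i(u)\lesssim(\rho+t_i)/S\lesssim\varepsilon$. With probability tending to one, $G$ maps the unit cube into itself for every $\beta\in\mathcal U$. Brouwer's theorem gives a fixed point, and it satisfies $u_i\lesssim(\rho+t_i)/S$. The corresponding $x$ is regular.

The likelihood is strictly decreasing in the size of an isolated node. It is strictly concave in the logarithms of the active sizes when there are at least three active nodes, which holds with probability tending to one. Thus $x$ is the unique maximizer. ∎

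## S5. Proof of Theorem 1

Let $\psi$ be symmetric and admissible, and expand $\Psi\{\widehat\theta(\beta),\cdot\}$ around $\beta_0$. Its first and second derivatives are $\widetilde O(S^2)$. By Lemma 5 applied to $\partial_\beta\psi$, its gradient at $\beta_0$ is $\partial_\beta\Psi(\theta,\beta_0)+\widetilde O(\rho S)$. Applying Lemma 5 to $\psi$ itself now gives, uniformly over $\mathcal U$,
$$\Psi\{\widehat\theta(\beta),\beta\}-\Psi(\theta,\beta_0)\lesssim\rho S. \tag{S10}$$
If moreover $\sum_j\theta_j\psi'_{ij}=0$ for every $i$, then
$$\Psi\{\widehat\theta(\beta),\beta\}-\Psi(\theta,\beta_0)=\partial_\beta\Psi(\theta,\beta_0)^\top(\beta-\beta_0)+b(\psi)+\widetilde O(R). \tag{S11}$$

The fitted degrees equal the observed degrees, so the profile score can be written as
$$U(\beta)=\sum_{i<j}\widetilde W_{ij}\big[A_{ij}-p_{ij}\{\widehat\theta_i(\beta)\widehat\theta_j(\beta),\beta\}\big].$$
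Apply (S11) to each coordinate of $\psi_{ij}=\widetilde W_{ij}p_{ij}$. Its hypothesis is (2). The derivative in $\beta$ is $\sum_{i<j}v_{ij}\widetilde W_{ij}W_{ij}^\top=\mathcal I$. Since $z^2p''_{ij}=-2p_{ij}v_{ij}$, we have $b(\psi)=-B$. Therefore
$$U(\beta)=\sum_{i<j}\widetilde W_{ij}e_{ij}+B-\mathcal I(\beta-\beta_0)+\widetilde O(R). \tag{S12}$$

The first two terms are $O_p(\rho S)$. By (C4), with probability tending to one, $U(\beta)^\top(\beta-\beta_0)<0$ on the boundary of $\mathcal U$. The profile log likelihood is finite and concave, and $U(\beta)$ is a supergradient at each $\beta\in\mathcal U$. It therefore has a maximizer, and all maximizers lie in $\mathcal U$.

At any maximizer, $U(\widehat\beta)=0$, and (S12) gives the stated expansion. The sum $\mathcal I^{-1/2}\sum_{i<j}\widetilde W_{ij}e_{ij}$ has identity covariance and independent summands bounded by $C/S$, so Lindeberg's theorem applies. The bound on the bias follows from (S3) and (C4). ∎

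## S6. Proof of Theorem 2

Write $x=\widehat\theta$, use hats for plug-in quantities, and put $\widehat a_i=x_i/\widehat V_i$ for active $i$. Evaluating the fitted sum in Lemma 4(b) at $\widehat\beta$ changes it by $\widetilde O(\rho)$, so the bound remains valid.

The choice $\psi=v$ gives $\widehat a_i/a_i-1\lesssim\varepsilon$. The choice $\psi_{ij}=\widetilde W_{ij}v_{ij}$, together with (2), gives $\widehat V_i^{-1}\sum_j\widehat v_{ij}\widetilde W_{ij}\lesssim\varepsilon$. By the definition of $\widehat g$,
$$\sum_j\widehat v_{ij}\{(\widehat g_i-g_i)+(\widehat g_j-g_j)\}=\sum_j\widehat v_{ij}\widetilde W_{ij}.$$
Lemma 3 then yields $\widehat g_i-g_i\lesssim\varepsilon$ on the active nodes. Using (S10), we obtain
$$\widehat{\mathcal I}-\mathcal I\lesssim\varepsilon S^2+\rho S\lesssim\varepsilon S^2. \tag{S13}$$

For the bias, let $\chi_{ij}(z,\beta)=zK_{ij}(\beta)^2/\{1+zK_{ij}(\beta)\}^3$, which is admissible. Then
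$$B=\sum_{i\ne j}a_i\widetilde W_{ij}\,\theta_j\chi_{ij}(\theta_i\theta_j,\beta_0),$$
and $\widehat B$ is the same sum with plug-in quantities. Terms involving an isolated node vanish at $x$. We pass from $\widehat B$ to $B$ in three steps.

1. Replace $\widehat a_i$, $\widehat g_i$, and $\widehat\beta$ by their true values. This costs $\widetilde O(\varepsilon S^{-1}\sum_{i,j}t_it_j^2)=\widetilde O(\rho\varepsilon S)$.
2. Replace $x_j$ by $\theta_j$. Since $|\partial_y\{y\chi_{ij}(sy)\}|\le Csy$, this costs $\widetilde O(\sum_jt_j|\delta_j|)=\widetilde O(\rho\varepsilon S)$.
3. Replace $x_i$ by $\theta_i$. For each $j$, apply Lemma 4(a) with $s=\theta_j$ to the array $\psi_{ji}=Sa_i\widetilde W_{ij}\chi_{ij}$. The total cost is $\widetilde O\{S^{-1}\sum_j\theta_j^2(\rho+t_j)\}=\widetilde O(\rho\varepsilon S)$.

Thus $\widehat B-B\lesssim\rho\varepsilon S$. By (S3) and (S13),
$$\widehat{\mathcal I}^{-1}\widehat B-\mathcal I^{-1}B\lesssim\rho\varepsilon/S\le R/S^2 .$$
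This difference is $o_p(1/S)$, and the result follows from Theorem 1. ∎

## S7. Proofs of Theorems 3 and 4

*Proof of Theorem 3.* Under the parameter indexed by $h$, the log odds of the pair $(i,j)$ change by $w_{ij}=\widetilde W_{ij}^\top\mathcal I^{-1/2}h=O(1/S)$. The log likelihood ratio is
$$\sum_{i<j}\{w_{ij}A_{ij}-\log(1-p_{ij}+p_{ij}e^{w_{ij}})\}=h^\top\mathcal I^{-1/2}\sum_{i<j}\widetilde W_{ij}e_{ij}-\tfrac12\|h\|^2+O(1/S).$$
The experiments are thus locally asymptotically normal with identity information. In such experiments, the local asymptotic minimax theorem bounds the risk of any estimator of $h$ below by $E\lambda(Z)$, in the sense displayed in Theorem 3 (van der Vaart and Wellner, 1996, Theorem 3.11.5). Apply it to $\mathcal I^{1/2}(T_n-\beta_0)$.

For attainment, note that for every vector $w$,
$$w^\top\mathcal Iw=\min_{u\in\mathbb R^n}\sum_{i<j}v_{ij}(w^\top W_{ij}-u_i-u_j)^2. \tag{S14}$$
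For fixed $h$, the sizes and the $v_{ij}$ change by factors $1+O(1/S)$, and hence so does (S14). The perturbed models satisfy the same conditions with a larger $C_0$. Theorems 1 and 2 apply to them and give equality. ∎

*Proof of Theorem 4.* By the inequalities of Markov and Chebyshev, $\sum_{j\in\mathcal P}\theta_j=o_p(S)$ and, with probability tending to one, $\sum_{j\in\mathcal P\cap\mathcal T}\theta_j\ge cS/L$. Given such a pilot set, the mean of $d_i^{\mathcal P}$ lies between $c\theta_iS/L$ and $C\theta_iS$.

By Bernstein's inequality, with probability tending to one, $cS^2/L\le m^{\mathcal P}\le CS^2$ and
$$c\theta_iS/L-CL\le d_i^{\mathcal P}\le C\theta_iS+CL\qquad\text{for all }i\notin\mathcal P .$$
Hence every node outside $\mathcal P$ with $\theta_i\le S^{1/8}$ is retained, and every retained node has $\theta_i\lesssim S^{1/7}$. By (C5), the removed nodes have total size $o_p(S)$. The retained network therefore satisfies (C1) and (C2). Its squared sizes sum to $\widetilde O(S^{8/7})$, so it also satisfies (C3), with suitable fixed constants.

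Let $\mathcal I_{\rm tr}$ be its information matrix. By (S14), $w^\top\mathcal I_{\rm tr}w\le w^\top\mathcal Iw$. For a unit vector $w$, the minimizer in (S14) for the retained network is bounded, by (S2). Extending it by zero shows that
$$w^\top\mathcal Iw\le w^\top\mathcal I_{\rm tr}w+CS\sum_{i\ {\rm removed}}\theta_i .$$
Thus $\mathcal I_{\rm tr}=\mathcal I+o_p(S^2)$, and the retained network satisfies (C4).

Selection uses only $\mathcal P$ and links with an endpoint in $\mathcal P$. Conditionally on these, the retained network follows Model (1). Theorem 2 holds along every sequence of models satisfying its conditions with fixed constants, so it holds uniformly over such models and can be applied conditionally. This proves both limits. The same argument under each fixed $h$ shows that the bound is attained. ∎

## S8. Proof of Theorem 5

Put $\psi^*_{ij}=\psi_{ij}-(\gamma_i+\gamma_j)p_{ij}$, and let $\Psi^*$ be its total. This array is admissible. By the definition of $\gamma$, it satisfies the hypothesis of (S11), and $\partial_\beta\Psi^*=J=O(S^2)$. In particular, $\sigma^2=O(S^2)$.

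We have $\Psi=\Psi^*+\sum_i\gamma_iD_i$ and $D_i(\widehat\theta,\widehat\beta)=d_i$. Since $Q=o(S)$, equation (S11) and Theorem 1 give
$$\Psi(\widehat\theta,\widehat\beta)-\Psi(\theta,\beta_0)=\sum_{i<j}\zeta_{ij}e_{ij}+o_p(S),\qquad\zeta_{ij}=\gamma_i+\gamma_j+\widetilde W_{ij}^\top\mathcal I^{-1}J .$$
The $\zeta_{ij}$ are bounded, and (2) gives $\sum_{i<j}v_{ij}\zeta_{ij}^2=\sigma^2$. Lindeberg's theorem yields normality.

Apply the argument for $\widehat g$ in Section S6 to the admissible array $z\,\partial_z\psi^*_{ij}$. It gives $\widehat\gamma_i-\gamma_i\lesssim\varepsilon$. Equations (S10) and (S13) then give $\widehat\sigma^2-\sigma^2=o_p(S^2)$.

For optimality, let $h$ be a scalar. Move $\beta_0$ by $h\mathcal I^{-1}J/\sigma$, and move $\log\theta_i$ by $h(\gamma_i-g_i^\top\mathcal I^{-1}J)/\sigma$. The log odds change by $h\zeta_{ij}/\sigma$, so this path is locally asymptotically normal with unit information. Since $\Psi^*$ has zero gradient in the sizes, $\Psi$ changes by
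$$\frac h\sigma\Big\{J^\top\mathcal I^{-1}J+\sum_{i<j}v_{ij}(\gamma_i+\gamma_j)\zeta_{ij}\Big\}+O(1)=h\sigma+O(1).$$
The lower bound follows as in Theorem 3.

Along the path, $g$ and $\gamma$ change by $O(1/S)$, by (S2). Hence $\sigma$ changes by a factor $1+o(1)$. The normal limit proved above thus holds for every fixed $h$, and the bound is attained. ∎

## S9. Proof of Proposition 2

The numbers $n^{1/2}\theta_i$ are uniformly integrable under the uniform distribution on nodes, and their maximum is $o(n)$. Hence $S\asymp n^{1/2}$ and (C5) holds. Condition (C2) holds with $\mathcal T=\{k>N/2\}$. Uniform integrability also gives
$$\max_i\theta_i=o(S),\qquad\max_i\sum_j\theta_j\min(1,\theta_i\theta_j)=o(S).$$
In each sum over partners below, we may therefore replace $1+\theta_i\theta_jK_{ij}$ by one and ignore the exclusion of $j=i$.

Put $K=e^{\beta_0}$ and $\overline W=K/(1+K)$. Uniformly in $i$,
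$$V_i=\theta_iS\{(1+K)/2+o(1)\},\qquad\sum_jv_{ij}(W_{ij}-\overline W)=o(V_i).$$
By (S2), $\widetilde W_{ij}=W_{ij}-\overline W+o(1)$ uniformly. Substitute this into (3), summing over $i$ first in $B$. We obtain
$$\mathcal I=S^2\Big\{\frac K{4(1+K)}+o(1)\Big\},\qquad B=Q\Big\{\frac{K(K-1)}{(1+K)^2}+o(1)\Big\}.$$
This proves (C4) and the formula for the bias.

Finally, $Q\asymp n^{2/(\tau-1)-1}$ for $2<\tau<3$, and $Q=O(\log n)$ for $\tau\ge3$. Comparing $Q$ with $S$ and with $S^{6/5}$ gives the thresholds $7/3$ and $9/4$. ∎

## S10. Directed networks

Represent the network by $n$ senders and $n$ receivers, with one dyad between sender $i$ and receiver $j$ whenever $i\ne j$. Rescale the sizes so that the two sides have equal totals. All sums over pairs now run over existing dyads. Assume (C1)–(C4), with $\mathcal T$ having total size at least $S/C_0$ on each side. Then (S1) and Lemmas 2, 4, and 5 hold with the same proofs. Only the inversion of $I+P$ changes.

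Suppose that $\nu$ has mass at least $\kappa$ on each side and $\max_j\nu_j\le\kappa/4$. Two rows of $P$ from the same side then share mass at least $\kappa/2$. If $(I+P)u=y$, the oscillation of $u$ on either side is at most $2\|y\|_\infty$ plus $1-\kappa/2$ times its oscillation on the other side. Both oscillations are thus at most $4\|y\|_\infty/\kappa$.

It follows that the kernel of $I+P$ is spanned by the vector equal to $1$ on senders and $-1$ on receivers. The range consists of those $y$ for which $\sum_i\omega_iy_i$ is the same on both sides, and $P$ preserves this range. For $y$ in the range, define $(I+P)^{-1}y$ as the solution whose sender coordinates sum to zero. It depends continuously on $(P,y)$, and its norm is at most $(1+4/\kappa)\|y\|_\infty$.

In every system solved above, the numbers $\omega_iy_i$ are row sums of an array indexed by dyads, so $y$ lies in the range. The bounds in (S2) and Lemma 3, and the fixed point argument, therefore hold with this inverse. The fitted sizes are unique up to multiplying all senders and dividing all receivers by one constant, which changes no fitted probability. The proofs of Theorems 1–3 and 5 now apply as written. ∎
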